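\documentclass{amsart}
\usepackage{amssymb,enumerate,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[equation]{Example}
\newcommand{\mco}{\mathcal O}
\newcommand{\TT}{\mathbb T}
\newcommand{\fullT}{\widetilde{\mathbb T}}
\newcommand{\Rt}{\widetilde R}
\newcommand{\Lt}{\widetilde\Lambda}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\fo}{\mathfrak o}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fh}{\mathfrak h}
\newcommand{\bD}{\mathbf D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\sw}{\mathsf w}
\newcommand{\GL}{\mathrm{GL}}
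\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\fitt}{Fitt}
\DeclareMathOperator{\hh}{H}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\cInd}{c-Ind}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Tam}{Tam}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Congruence ideals at arbitrary ramification]{Congruence ideals of Hecke algebras\\ at arbitrary ramification}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Iyengar, Khare and Manning factor the congruence ideal of a weight two newform of squarefree level into a Selmer term and local terms. We extend their formula to arbitrary ramification away from $p$, and to conjugate self-dual representations of $\GL_n$. For the full Hecke algebra the local term is always the Tamagawa ideal of the adjoint representation. For the anemic Hecke algebra it is given by Hall--Littlewood polynomials; it is the Tamagawa ideal for discrete series, but not in general. We also show that the factorization can fail at non-split Cartan level.
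\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

An eigenform defines an augmentation $\lambda\colon\TT\to\mco$ of a Hecke algebra, where $\mco$ is the ring of integers of a $p$-adic field $E$. Its congruences with other forms are recorded by the ideal $\eta_\lambda(\TT)=\lambda(\TT[\Ker\lambda])$. Since the work of Hida and Wiles, this ideal has been studied through the adjoint motive of the form.

For newforms of weight two and squarefree level, Iyengar, Khare and Manning \cite[Theorem~6.3]{IKM} show that $\eta_\lambda(\TT)$ is the Fitting ideal of the adjoint Bloch--Kato Selmer group times the congruence ideals of local deformation rings. The answer is the same for the anemic and the full Hecke algebra, and at a prime where oldforms are allowed the local term is a Tamagawa ideal \cite[Corollary~6.11]{IKM}. They raise the prospect of such an identity in higher rank. Their computations start from equations for the local rings, which are out of reach in general. Here we find the local terms without equations, in every rank and for every kind of ramification.

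\subsubsection*{Hecke algebras}
Let $F$ be an imaginary CM field with real subfield $F^+$, and $\pi$ a regular algebraic, conjugate self-dual, cuspidal representation of $\GL_n(\mathbb A_F)$. Let $p\ge 2(n+1)$ be a prime unramified in $F$, and $r_\pi\colon G_F\to\GL_n(\mco)$ the Galois representation of $\pi$, with $E$ large. We make the usual assumptions for automorphy lifting:
\begin{itemize}
\item $\pi$ is unramified outside a finite set $\Sigma$ of places of $F^+$ prime to $p$, and the places in $\Sigma$ or above $p$ split in $F$;
\item for each embedding, the Hodge--Tate weights of $r_\pi$ differ by at most $p-2$;
\item $\bar r_\pi$ is absolutely irreducible on $G_{F(\zeta_p)}$.
\end{itemize}
For $v\in\Sigma$ choose a place of $F$ above $v$, and let $\pi_v$ and $\rho_v$ be the local components of $\pi$ and $r_\pi$ there. Nothing is assumed about them.

Consider the $\pi'$ of the same kind and weight, unramified outside $\Sigma$, with $\bar r_{\pi'}\cong\bar r_\pi$ and with $\pi'_v$ in the Bernstein component of $\pi_v$ for $v\in\Sigma$. The \emph{anemic} Hecke algebra $\TT\subset\prod_{\pi'}\bar E$ is generated over $\mco$ by their unramified Hecke eigenvalues.

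The full algebra is obtained by adjoining $U$-operators at the level of $\pi$. By \cite{BK}, the component of $\pi_v$ is the category of modules over a tensor product of affine Hecke algebras, one for each inertial class $\fo$ in the cuspidal support. Write $t_\fo^{-1}$ for their parameters and $x_{\fo,1},\dots,x_{\fo,m_\fo}$ for their Bernstein generators. Normalize these so that integral supercuspidals have unit eigenvalues, and generalized Steinberg representations have weights $(y,t_\fo y,t_\fo^2y,\dots)$, called \emph{segments}. Being generic, $\pi_v$ is induced from generalized Steinberg representations. Cut the variables of class $\fo$ into consecutive \emph{blocks} of sizes
\begin{equation}\label{eq:nu}
\nu_{\fo,j}=\#\{\text{segments of $\pi_v$ of class $\fo$ and length}\ge j\},\qquad j=1,2,\dots.
\end{equation}
Let $W_\nu$ be the group of permutations preserving the blocks, and $\Lt_v=\mco[x^{\pm1}]^{W_\nu}$. In the module attached to $\pi'_v$, let $(\pi'_v)^\nu$ be the subspace on which the finite Hecke algebra of $W_\nu$ acts by the index character. It is a $\Lt_v$-module, and $\pi_v^\nu$ is a line. In the Iwahori component it is the space of invariants under the parahoric subgroup of type $\nu$. The \emph{full} Hecke algebra $\fullT$ is generated by $\TT$ and the $\Lt_v$, acting on $\bigoplus_{\pi'}\bigotimes_{v}(\pi'_v)^\nu$. Both algebras have an augmentation $\lambda$ defined by $\pi$.

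\subsubsection*{Factorization of congruence ideals}
Let $\Ad$ be the adjoint lattice of $r_\pi$, with its action of $G_{F^+}$, and $\Tam_v$ its Tamagawa ideal at $v$.

\begin{theorem}\label{th:main}
With the assumptions above,
\begin{align*}
\eta_\lambda(\fullT)&=\fitt_\mco\hh^1_{\mathrm f}(F^+,\Ad\otimes E/\mco)\prod_{v\in\Sigma}\Tam_v,\\
\eta_\lambda(\TT)&=\fitt_\mco\hh^1_{\mathrm f}(F^+,\Ad\otimes E/\mco)\prod_{v\in\Sigma}\frac{\Tam_v}{L_v(1,\Ad)\,\fh(\rho_v)}\,.
\end{align*}
If $\pi_v$ is essentially square integrable, then $L_v(1,\Ad)\,\fh(\rho_v)=\mco$.
\end{theorem}

The ideal $\fh(\rho_v)$ is defined in Section~\ref{se:HL} by finitely many values of Hall--Littlewood polynomials. It depends only on the cuspidal support of $\pi_v$. For instance, in the Iwahori component it is generated by the values $Q_\mu(x;q_v^{-1})$ at the Satake parameter $x$. If $\rho_v\otimes E$ is a sum of characters that are distinct on inertia, the local term for $\TT$ is $\Tam_v$ times the index of $\mco[\rho_v(I_v)]$ in $\mco[\rho_v(G_v)]$. So the equality $\eta_\lambda(\TT)=\eta_\lambda(\fullT)$ found at squarefree level does not persist.

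Theorem~\ref{th:newforms} is the version for classical newforms and all odd $p$, and it includes the Wiles defect. One might hope for a factorization at every level subgroup; Example~\ref{ex:cartan} shows that this is false. In rank greater than two we do not find a closed formula for the Wiles defect, nor do we treat the anemic algebra at a general parahoric level.

\subsubsection*{Relation to earlier work}
The passage from local to global congruence ideals is that of \cite{IKM}, which builds on \cite{BKM}. For $\GL_2$, Tamagawa factors appear in the congruence ideals of cohomology groups in \cite{DFG}, and in quantitative level lowering in \cite{PW,KO}. Clozel, Harris and Taylor \cite{CHT} saw that in rank $n$ congruences are controlled by the genericity of mod $p$ automorphic forms, a conjectural form of Ihara's lemma. Over function fields this genericity follows from the Fourier expansion. We use it there to prove a local statement, which then applies over number fields. The main external inputs are theorems of Helm and Moss, Lafforgue, and Gaitsgory.

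\subsubsection*{Leitfaden}
Section~\ref{se:ideals} reduces the problem to the computation of a conductor. Section~\ref{se:HL} constructs invariant functions lying in it, and Section~\ref{se:ff} supplies the tool for showing that they generate it. The local terms are computed in Section~\ref{se:local}, and the global results are proved in Section~\ref{se:NT}.

\section{Congruence ideals}\label{se:ideals}

From now on $p$ is any odd prime, $\varpi$ is a uniformizer of $\mco$, and $k$ is the residue field. Our assertions can be checked after a finite extension of $E$, or over its completed maximal unramified extension, and we extend scalars freely. We abbreviate maximal Cohen--Macaulay to MCM, allowing the zero module.

Let $A$ be a complete noetherian local $\mco$-algebra with an augmentation $\lambda$ whose kernel $\fp$ is a regular point of height $c$. The congruence ideal $\eta_\lambda(M)$ of a finitely generated $A$-module $M$ is the image of
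\[
\operatorname{Ext}^c_A(\mco,M)\otimes\Hom_A(M,\mco)\longrightarrow\operatorname{Ext}^c_A(\mco,\mco)/\text{torsion}\cong\mco.
\]
Let $\Phi_\lambda(A)$ be the torsion of $\fp/\fp^2$. The Wiles defect $\delta_\lambda(A)$ is the length of $\Phi_\lambda(A)$ minus that of $\mco/\eta_\lambda(A)$. We use three facts from \cite[Section~2]{IKM}.
\begin{enumerate}[\quad\rm(a)]
\item If $A$ is a complete intersection, then $\eta_\lambda(A)=\fitt\Phi_\lambda(A)$.
\item If $M$ is a module over a quotient of $A$ with the same localization at $\fp$, then $\eta_\lambda(M)$ may be computed over that quotient.
\item Factoring out an $M$-regular element $y\in\fp\setminus\fp^{(2)}$ multiplies $\eta_\lambda(M)$ and $\fitt\Phi_\lambda(A)$ by the same ideal.
\end{enumerate}

\subsection*{Conductors}
Suppose $A$ is Gorenstein and $\mco$-flat. A \emph{modification} of $A$ is a finite $A$-algebra $A'$ that is MCM over $A$ and has $A'_\fp=A_\fp$. We compute $\eta_\lambda(A')$ over $A$. The \emph{conductor} of $A'$ is
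\[
\fc(A')=\{\lambda(\xi(1))\mid\xi\in\Hom_A(A',A)\}.
\]
For $A'=A/I$ this is $\lambda(A[I])$, and the next formula is \cite[Theorem~3.5]{IKM}.

\begin{lemma}\label{le:conductor}
Conductors are multiplicative in completed tensor products, and are unchanged modulo regular sequences in $\fp$. One has $\eta_\lambda(A)=\fc(A')\,\eta_\lambda(A')$.
\end{lemma}

\begin{proof}
The module $\Hom_A(A',A)$ is a canonical module of $A'$, and its formation commutes with both operations; see \cite[\S3.3]{BH}. By (c) we may therefore assume that $A$ is finite and flat over $\mco$. Let $e$ be the idempotent of $\lambda$ in $A[1/p]$ or $A'[1/p]$. Then $\eta_\lambda(A')=\{a\in\mco\mid ae\in A'\}$, so its inverse is the set of values $\epsilon(e)$ for $\epsilon\in\Hom_\mco(A',\mco)$. These $\epsilon$ are the maps $\epsilon_A\circ\xi$, where $\epsilon_A$ generates $\Hom_\mco(A,\mco)$. Finally $\xi(e)=\lambda(\xi(1))e$.
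\end{proof}

\subsection*{Tamagawa ideals}
Let $K/\QQ_\ell$ be finite, with $\ell\ne p$, residue field $\FF_q$, inertia group $I$, and arithmetic Frobenius $\phi$. Let $\rho\colon G_K\to\GL_n(\mco)$ be \emph{generic}, that is, $\hh^2(G_K,\Ad)$ is finite for $\Ad=\End(\rho)$. This is equivalent to the genericity of the corresponding representation of $\GL_n(K)$. As in \cite[I.4.2.2]{FPR}, the Tamagawa ideal is
\[
\Tam(\rho)=\fitt_\mco\big(\hh^1(I,\Ad)_{\mathrm{tors}}\big)^{\phi=1}.
\]
The lifting ring $R^\square$ of $\bar\rho$ is a reduced, flat complete intersection of relative dimension $n^2$ \cite[\S2]{Sh18}. It is regular at the augmentation $\lambda$ given by $\rho$.

\begin{lemma}\label{le:tam}
One has $\eta_\lambda(R^\square)=\fitt\Phi_\lambda(R^\square)=\Tam(\rho)\,L(1,\Ad)^{-1}$.
\end{lemma}

\begin{proof}
The dual of $\fp/\fp^2$ is the module of cocycles with values in $\Ad\otimes E/\mco$, and the coboundaries are divisible. So $\Phi_\lambda(R^\square)$ is dual to the quotient of $\hh^1(G_K,\Ad\otimes E/\mco)$ by its divisible part, which is
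$\hh^2(G_K,\Ad)=\hh^1(I,\Ad)/(\phi-1)$. The torsion of $\hh^1(I,\Ad)$ contributes $\Tam(\rho)$. Its free quotient is rationally dual to $\Ad^I(1)$, and contributes $L(1,\Ad)^{-1}$. Now use (a).
\end{proof}

\subsection*{Reduction to the tame case}
The \emph{type} of a lift to $\bar E$ is the semisimplification of its restriction to $I$. Types correspond to Bernstein components. Let $R^\tau$ be the reduced flat quotient of $R^\square$ whose points have the type $\tau$ of $\rho$.

Let $I'$ be the kernel of a surjection $I\to\ZZ_p$, and call $\rho$ \emph{basic} if it is trivial on $I'$. Let $\theta$ run over the irreducible constituents of $\bar\rho|_{I'}$ up to conjugacy, with stabilizers $G_{K_\theta}$. By \cite[\S2.4.4]{CHT} and \cite[\S2]{Sh18}, each $\theta$ lifts and extends to a representation $\tilde\theta$ of $G_{K_\theta}$, every lift has the form
\begin{equation}\label{eq:tame}
\rho\cong\bigoplus_\theta\Ind_{G_{K_\theta}}^{G_K}(\tilde\theta\otimes\rho_\theta)\quad\text{with $\rho_\theta$ basic},
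\end{equation}
and $R^\square$ is a power series ring over the completed tensor product of the lifting rings of the $\bar\rho_\theta$. Fixing the type of $\rho$ amounts to fixing those of the $\rho_\theta$. Since $\Ad^{I'}=\bigoplus\Ind\End(\rho_\theta)$, the adjoint $L$-factor is the product of those of the $\rho_\theta$. By Lemma~\ref{le:conductor}, it suffices to compute conductors for basic representations.

\section{Hall--Littlewood polynomials}\label{se:HL}

Let $\mathcal X_n$ be the $\mco$-scheme of pairs $(\phi,\sigma)$ in $\GL_n$ with $\phi\sigma\phi^{-1}=\sigma^q$. It is a reduced, flat local complete intersection, and its complete local rings are the lifting rings of tame representations \cite[\S2]{Sh18}. Let $X_n$ be the open and closed subscheme where the eigenvalues of $\sigma$ have $p$-power order, and set $Z_n=\mco[X_n]^{\GL_n}$.

In this section $\fo$ denotes an orbit of $\zeta\mapsto\zeta^q$ on $\mu_{p^\infty}$, of size $d_\fo$, and $t_\fo=q^{-d_\fo}$. We identify a type with the characteristic polynomial $D(T)$ of $\sigma$. Its roots form a union of orbits, with multiplicities $m_\fo=m_\fo(D)$. An irreducible representation over $\bar E$ involves a single orbit, and is determined by that orbit and $x=\det\phi$. Hence
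\[
Z_n[1/p]=\prod_D\Lambda_D[1/p],\quad\text{where }\Lambda_D=\mco[x_{\fo,i}^{\pm1}\mid i\le m_\fo]^W\text{ and }W=\prod_\fo S_{m_\fo}.
\]
Put $(t;t)_m=\prod_{j=1}^m(1-t^j)$ and $J(D)=\prod_\fo(t_\fo;t_\fo)_{m_\fo}$. Let $B_n$ be the $\mco$-algebra of functions on the types of degree $n$ generated by the coefficients of $D$. It is a subring of $Z_n$.

\begin{lemma}\label{le:B}
The pairing $(f,g)\mapsto\sum_Df(D)g(D)/J(D)$ is perfect on $B_n$.
\end{lemma}

\begin{proof}
Let $\varphi$ be the automorphism $s_i\mapsto s_i^q$ of the power series ring $\mco[\![s_1-1,\dots,s_n-1]\!]^{S_n}$. Its fixed scheme is cut out by $n$ equations. At a fixed point the $s_i$ are roots of unity, so the special fibre is a single point, and the scheme is a finite flat complete intersection.

Near a type $D$, take as coordinates the $j$th elementary symmetric functions of $\log(s_i/\zeta)$, over the $s_i$ close to a root $\zeta$. The map $\varphi$ permutes these along each orbit and multiplies them by $q^j$. So the Jacobian $\det(1-d\varphi^{-1})$ is $J(D)\ne0$. The fixed scheme is thus reduced, with ring $B_n$. The claim is now Tate's formula for the different of a complete intersection \cite[Appendix]{MR}.
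\end{proof}

In particular, the adjoint of $B_{a+b}\to B_a\otimes B_b$ is a $B_{a+b}$-linear \emph{transfer}
\begin{equation}\label{eq:transfer}
B_a\otimes B_b\to B_{a+b},\qquad h\mapsto\Big(D\mapsto\sum_{D'D''=D}\frac{J(D)}{J(D')J(D'')}\,h(D',D'')\Big).
\end{equation}

\subsection*{A shuffle product}
For representations $V',V''$ over $\bar E$ set
\[
c(V',V'')=\prod\frac{x'-t_\fo x''}{x'-x''},
\]
the product being over pairs of constituents of $V'$ and $V''$ with the same orbit $\fo$. For $f\in Z_a$ and $g\in Z_b$ define
\[
(f*g)(V)=\sum f(V')\,g(V'')\,c(V',V''),
\]
summed over the ways to divide the constituents of $V$ into $V'$ and $V''$ of dimensions $a$ and $b$. Symmetrization cancels the poles, so $f*g\in Z_n[1/p]$ for $n=a+b$.

\begin{lemma}\label{le:shuffle}
The function $f*g$ lies in $Z_n$.
\end{lemma}

\begin{proof}
We start with two descriptions of $c$. With $s=1+\sigma+\dots+\sigma^{q-1}$,
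\begin{equation}\label{eq:c}
c(V',V'')=\frac{\det(1-s^{-1}\phi\mid\Hom(V',V''))}{\det(1-\phi\mid\Hom(V',V''))}
\end{equation}
whenever the denominator is nonzero. Indeed $s^{-1}\phi(\sigma-1)=(\sigma-1)\phi$, so the summand where $\sigma-1$ is invertible contributes $1$. On the remaining summand $s$ has the single eigenvalue $q$, and $\det(1-z\phi)=\prod(1-z^{d_\fo}x''/x')$.

Next suppose that $V\cong\bar E[T]/(D)$ is cyclic for $\sigma$. Its constituents with orbit $\fo$ form one segment $(y,t_\fo y,\dots)$, starting from the socle. Then $c(V',V'')=0$ unless $V'$ consists of an initial piece of each segment, that is, $V'=D''(\sigma)V$ for a factorization $D=D'D''$. In that case the product telescopes to $J(D)/J(D')J(D'')$.

The strata of $X_{n,\bar k}$ given by the Jordan type of $\sigma$ are irreducible of dimension $n^2$, so their closures are the irreducible components. Each stratum contains a point $\bigoplus_j\bar V_j$ such that each $\bar V_j$ is cyclic for $\sigma$, and eigenvalues of $\phi$ on different summands have ratios outside $q^\ZZ$. As $X_n$ is flat and Cohen--Macaulay, it suffices to show that $f*g$ lies in the complete local ring $R$ at each such point.

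There are no extensions between different $\bar V_j$, so the universal lift is a sum $\bigoplus V_j$ with $V_j\cong R[T]/(D_j)$. The polynomial $D_j$, of degree $n_j$, defines a map $B_{n_j}\to R$. Fix splittings $n_j=a_j+b_j$ with $\sum a_j=a$, and let $R'$ be the base change of $\bigotimes_j(B_{a_j}\otimes B_{b_j})$ along $\bigotimes_jB_{n_j}\to R$. Over $R'$ we have $D_j=D'_jD''_j$, and the free representations $V'_j=D''_j(\sigma)V_j$ and $V''_j=V_j/V'_j$. The element
\[
f\big(\textstyle\bigoplus V'_j\big)\,g\big(\bigoplus V''_j\big)\prod_{i\ne j}c(V'_i,V''_j)
\]
lies in $R'$, since the denominators in \eqref{eq:c} are units. Apply the transfer $R'\to R$ obtained from \eqref{eq:transfer}, and sum over the splittings. By the cyclic case, the result agrees with $f*g$ at every $\bar E$-point of $R$.
\end{proof}

\subsection*{Functions supported on a type}
For $\mu\in\ZZ^m$ decreasing, in which $a$ occurs $m_a$ times, set
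\[
Q_\mu(x;t)=(1-t)^m\sum_{w\in S_m}w\Big(x^\mu\prod_{i<j}\frac{x_i-tx_j}{x_i-x_j}\Big)=P_\mu(x;t)\prod_{a\in\ZZ}(t;t)_{m_a}.
\]
The Hall--Littlewood polynomial $P_\mu$ is the sum of the distinct permutations of $x^\mu\prod_{\mu_i>\mu_j}(x_i-tx_j)/(x_i-x_j)$. It has coefficients in $\ZZ[t]$, and is the orbit sum of $x^\mu$ plus terms lower in the dominance order \cite[III.1--2]{Mac}.

A \emph{shape} is a sequence $\kappa=(n_a)_{a\in\ZZ}$ of nonnegative integers with sum $n$. It is a \emph{composition} if its support is $\{0,\dots,s\}$ for some $s$. We view $B_\kappa=\bigotimes B_{n_a}$ as a ring of functions of sequences $\bD=(D_a)$ of types with $\deg D_a=n_a$. Given $\bD$, let $\mu^\fo$ be the weight in which $a$ occurs $m_\fo(D_a)$ times. Put
\[
P_\bD=\prod_\fo P_{\mu^\fo}(x_\fo;t_\fo),\qquad J(\bD)=\prod_aJ(D_a),\qquad Q_\bD=J(\bD)P_\bD=\prod_\fo Q_{\mu^\fo}(x_\fo;t_\fo)
\]
on the type $\prod D_a$, and extend these functions by zero. The $P_\bD$ form a basis of $Z_n[1/p]$.

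\begin{proposition}\label{pr:basis}
A finite sum $z_h=\sum h(\bD)P_\bD$ lies in $Z_n$ if and only if the restriction of $h$ to each shape $\kappa$ lies in $B_\kappa$.
\end{proposition}

\begin{proof}
If $h=\bigotimes h_a\in B_\kappa$, then $z_h$ is the shuffle product of the functions $h_a\cdot(\det\phi)^a$, in decreasing order of $a$. So the condition is sufficient.

Conversely let $z_h\in Z_n$. Define the \emph{size} of $\prod x_{\fo,i}^{b_{\fo,i}}$ to be $\sum d_\fo b_{\fo,i}^2$. The leading monomials of $P_\bD$ have size $\sum a^2n_a$, and the others are smaller. Choose $\kappa$ of maximal size among the shapes on which $h\ne0$. Over $B=B_\kappa[y_a^{\pm1}]$ consider the representation $\bigoplus_aB[T]/(D_a)$, where $\sigma=T$ and, on the $a$th summand, $\phi=y_a\varphi_a$ with $\varphi_a(g(T))=g(T^q)$. The value of $z_h$ on it lies in $B$.

On a constituent of the $a$th summand, $x$ is a constant times $y_a^{d_\fo}$. So a monomial contributes to the coefficient of $\prod y_a^{an_a}$ only if its exponents on each summand have weighted average $a$. By convexity and maximality they then all equal $a$. The coefficient is therefore $h|_\kappa\cdot\prod(\det\varphi_a)^a$. Each $\det\varphi_a$ is a unit, as one sees modulo the maximal ideal of $B_\kappa$. Thus $h|_\kappa\in B_\kappa$. Subtract this part of $z_h$ and repeat.
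\end{proof}

Let $\rho$ be basic of type $D$, and let $Y_\kappa$ be the set of $\bD$ of shape $\kappa$ with product $D$. We define $\fh(\rho)$ to be the smallest fractional ideal such that
\begin{equation}\label{eq:h}
\big(\bD\mapsto Q_\bD(\rho)\big)\in\fh(\rho)\cdot B_\kappa|_{Y_\kappa}\quad\text{for every composition $\kappa$ of $n$}.
\end{equation}
In words, the values $Q_\bD(\rho)$ must be interpolated by a polynomial in the coefficients of the $D_a$, with coefficients in $\fh(\rho)$. For general $\rho$ set $\fh(\rho)=\prod\fh(\rho_\theta)$, using \eqref{eq:tame}. Write $Z_n[D]$ for the ideal of functions in $Z_n$ vanishing on all types other than $D$.

\begin{corollary}\label{co:values}
For $\rho$ basic, $\fh(\rho)$ is the ideal of values of $Z_n[D]$ at $\rho$. It is unchanged if all shapes are allowed in \eqref{eq:h}.
\end{corollary}

\begin{proof}
The ideal $Z_n[D]$ is spanned by the $z_h$ with $h\in B_\kappa$ supported on $Y_\kappa$. By Lemma~\ref{le:B}, the functions $h/J$ then run through the lattice dual to $B_\kappa|_{Y_\kappa}$. Since $z_h=\sum(h/J)(\bD)\,Q_\bD$, it remains to see that compositions suffice to generate $Z_n[D]$.

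Multiplying by a power of $\det\phi$, we may assume $\kappa$ has nonnegative support, and we induct on its size. If $\kappa$ is not a composition, pick $a\ge0$ with $n_a=0$ and $r=\sum_{b>a}n_b>0$. Let $h'$ be obtained from $h$ by lowering the indices $b>a$ by one. From $\det(1+z\phi)=\prod(1+z^{d_\fo}x_{\fo,i})$ it follows that $\tr(\wedge^r\phi)\,z_{h'}-z_h$ is a polynomial whose monomials have smaller size than $\kappa$. It lies in $Z_n[D]$, so the induction hypothesis applies to it and to $z_{h'}$.
\end{proof}

\subsection*{A trace}
Keep $\rho$ basic of type $D$. The indecomposable summands of its Frobenius-semisimple Weil--Deligne representation give segments $(y,t_\fo y,\dots)$, with $y$ on the kernel of the monodromy. Define blocks by \eqref{eq:nu}, and let $\Lt=\mco[x^{\pm1}]^{W_\nu}$. This is a finite algebra over $Z_n$, through $Z_n\to\Lambda_D$. Write $[i]$ for the number of the block containing $x_{\fo,i}$, and put
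\[
\gamma_\nu=\prod_\fo\frac{\prod_{[i]\le[j]}(1-t_\fo x_{\fo,j}/x_{\fo,i})}{\prod_{[i]<[j]}(1-x_{\fo,j}/x_{\fo,i})},\qquad \Tr_\nu(f)=\sum_{w\in W/W_\nu}w(f\gamma_\nu).
\]
The numerator includes the terms $i=j$, whose product is $J_0=\prod(1-t_\fo)^{m_\fo}$. We extend $\Tr_\nu(f)$ by zero to the other types.

Segments are in \emph{general position} if members of different segments of the same class have ratios outside $t_\fo^\ZZ$. A distribution of their members among the blocks is \emph{admissible} if the block number strictly increases along each segment. These are exactly the distributions at which $\gamma_\nu\ne0$.

\begin{lemma}\label{le:trace}
The following statements hold.
\begin{enumerate}[\quad\rm(1)]
\item $\Tr_\nu$ maps $\Lt$ into $Z_n$.
\item Any $Z_n$-linear map $\xi\colon\Lt\to Z_n$ has the form $f\mapsto\sum_{W/W_\nu}w(f\gamma)$ for a $W_\nu$-invariant rational function $\gamma$. If $\gamma$ vanishes on the divisors $x_{\fo,i}=t_\fo x_{\fo,j}$ with $[i]\le[j]$, then $\xi=\Tr_\nu(u\,\cdot)$ for some $u\in\Lt$.
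\item The value of $\Tr_\nu(1)$ at $\rho$ is $L(1,\Ad)^{-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The function $(1-t_\fo)x^b$ on the type $\fo$, extended by zero, lies in $Z_{d_\fo}$ by Lemma~\ref{le:B}. When all blocks have size one, the trace of a monomial is a shuffle product of such functions. In general, $\Tr_\nu(f)$ is the trace for blocks of size one of $f\prod(1-t_\fo x_{\fo,j}/x_{\fo,i})$, the product being over $i>j$ in the same block. This follows from the identity $\sum_{w\in S_m}w\prod_{i<j}(1-x_j/x_i)^{-1}=1$.

(2) The map $\xi$ has values in $Z_n[D]$ and is $\Lambda_D$-linear after inverting $p$. The different of $\Lt$ over $\Lambda_D$ is generated by the denominator of $\gamma_\nu$. This gives $\gamma$, and the vanishing hypothesis gives $u=\gamma/\gamma_\nu\in\Lt[1/p]$. The function $\gamma_\nu/J_0$ and the different are units at the prime $(\varpi)$. So it suffices to show that $\xi(\Lt)\subseteq J_0\Lambda_D$.

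Write $\xi(f)=z_h$. Multiply $f$ by $\prod_\fo(\prod_ix_{\fo,i})^{b_\fo}$, with the integers $b_\fo$ far apart. This reduces us to the case where the $\bD$ in the support of $h$ have distinct shapes. Proposition~\ref{pr:basis} and Lemma~\ref{le:B} then show that $J(\bD)$ divides $h(\bD)$, and $J_0$ divides $J(\bD)$.

(3) Both sides are Laurent polynomials in the starting points of the segments, so we may assume general position. By \eqref{eq:nu} there is just one admissible distribution: the $j$th member of each segment goes in block $j$. An ordered pair of segments of class $\fo$, with starting points $y,y'$ and lengths $l,l'$, contributes to $\gamma_\nu$ the telescoped product
\[
\prod_{i=1}^{\min(l,l')}\big(1-t_\fo^{\,l'-i+1}y'/y\big).
\]
This is $\det(1-q^{-1}\phi^{-1})$ on the inertia-invariant homomorphisms from the second summand to the first.
\end{proof}

\subsubsection*{Notes}
The rings $B_n$, and their role at general points of the special fibre, come from work of Helm and Shotton; see \cite{Sh22}. The product $*$ is modelled on the shuffle algebras of Feigin and Odesskii.

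\section{Cusp forms over function fields}\label{se:ff}

\subsection*{Depth zero representations}
Let $K$ be a local field with residue field $\FF_q$. Put $G=\GL_n(K)$, $\cK=\GL_n(\mco_K)$ and $\bar G=\GL_n(\FF_q)=\cK/\cK_1$. Let $H\supset\mco[\bar G]$ be the Hecke algebra of $\cK_1$. Let $\psi$ be a generic character of the upper unipotent group $U$ that is trivial on $U\cap\cK_1$ and generic on $U(\FF_q)$. Let $e\in\mco[\bar G]$ be the idempotent of $(U(\FF_q),\psi)$, and $\Gamma=\mco[\bar G]e$. For an $\mco[\bar G]$-lattice $M$ set $\cP_M=\cInd_\cK^GM$, and write $\cP=\cP_\Gamma$.

For each $g\in G$ there is $h_g\in H$ such that
\begin{equation}\label{eq:whittaker}
\sw(gf)=\sw(h_gf)
\end{equation}
for every $\cK_1$-fixed vector $f$ and every $\psi$-equivariant linear map $\sw$. To see this, use the Iwasawa decomposition to assume $g$ diagonal. If $g$ is not dominant, then $\psi$ is nontrivial on $U\cap g\cK_1g^{-1}$, and $h_g=0$ works. If $g$ is dominant, then $gf$ is fixed by the lower triangular part of $\cK_1$. Averaging $gf$ over $\cK_1$ is then averaging over $U\cap\cK_1$, which does not change $\sw$.

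\begin{proposition}\label{pr:centre}
Let $K$ have characteristic zero. The ring $\mathcal Z=\mco[\mathcal X_n]^{\GL_n}$ is the centre of the category of depth zero $\mco[G]$-modules, and it acts on an irreducible $\bar E$-representation by evaluation at its Langlands parameter. The module $\cP$ is the depth zero summand of $\cInd_U^G\psi$. It is admissible over $\mathcal Z$, and $\End_G(\cP)=\mathcal Z$.
\end{proposition}

\begin{proof}
The first assertion is the main theorem of \cite{HM}. By \cite[\S\S3, 5]{He}, the depth zero summand $\mathcal W$ of $\cInd_U^G\psi$ is projective and admissible over $\mathcal Z$, with endomorphism ring $\mathcal Z$. By \eqref{eq:whittaker}, it is generated by a function supported on $U\cK_1$. This gives a surjection $\cP\to\mathcal W$, so $\cP=\mathcal W\oplus\cP'$.

Consider a representation induced from a depth zero supercuspidal of a Levi subgroup. Its $\cK_1$-invariants are induced from a cuspidal representation of a finite Levi subgroup, so $e$ has rank one on them. It also has a unique Whittaker functional. Hence $\Hom_G(\cP',-)$ vanishes on it, and so on every irreducible $\bar E$-representation. As $\cP'$ is finitely generated and torsion-free, it is zero.
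\end{proof}

By \cite{Ka}, the algebra $H$ for $\FF_q(\!(T)\!)$ is isomorphic to the one for any sufficiently ramified $\ell$-adic field with residue field $\FF_q$. The isomorphism respects Langlands parameters \cite{ABPS}. Thus $eHe=\mathcal Z$ in characteristic $\ell$ as well. Since $\mathcal X_n$ depends only on $q$, we take $K$ to be such an $\ell$-adic field when studying its local rings.

\subsection*{Cohen--Macaulay cokernels}
For a lattice $M$, choose generators $\alpha_1,\dots,\alpha_a$ of $\Hom_G(\cP,\cP_M)$ and $\beta_1,\dots,\beta_b$ of $\Hom_G(\cP_M,\cP)$ over $\mathcal Z$. The matrix $C=(\beta_j\alpha_i)$ has entries in $\mathcal Z$.

\begin{theorem}\label{th:coker}
Over the lifting ring $R^\square$ of any tame $\bar\rho$, the cokernels of $C$ and of its transpose are MCM. They are locally free at every generic representation.
\end{theorem}

\begin{proof}
\emph{Step 1: factoring $C$.} For an $H$-module $\cS$, the matrix $C$ acts as the composite
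\begin{equation}\label{eq:factor}
(e\cS)^b\xrightarrow{\ \beta^*\ }\Hom_{\bar G}(M,\cS)\xrightarrow{\ \alpha^*\ }(e\cS)^a.
\end{equation}
Suppose $\cS=He\cS$ and $\cS$ is projective over $\bar G$. Then a surjection onto $\cS$ from a sum of copies of $He$ splits over $\bar G$, so $\beta^*$ is onto. Also, $\alpha^*(\iota)=0$ means that $eH\iota(M)=0$, and likewise modulo $\varpi$.

In particular, let $\cS$ be the $\cK_1$-invariants of a generic irreducible $\pi'$ of depth zero over $\bar E$. Then $\beta^*$ is onto and $\alpha^*$ is one-to-one, so $C$ has rank $\dim\Hom_\cK(M,\pi')$ at the parameter of $\pi'$. As $\pi'$ is induced from discrete series, this rank depends only on the restriction of the parameter to inertia. That restriction is locally constant on the open set of generic representations \cite[Lemmas~1.3.2, 1.3.4]{BLGGT}. This proves the last assertion.

\emph{Step 2: a global representation.} We construct a function field $\cF$ over $\FF_q$, places $u,v,w$, and an everywhere tame $\bar r\colon G_\cF\to\GL_n(k)$ such that:
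\begin{itemize}
\item $u$ and $v$ have degree one, $\bar r$ is trivial at $u$, and $\bar r$ is $\bar\rho$ at $v$;
\item the eigenvalues of a generator of tame inertia at $w$ form one Frobenius orbit of length $n$.
\end{itemize}
Choose such local homomorphisms at three places of $\FF_q(T)$; for $w$ of large degree $f$, use a primitive prime divisor of $q^{fn}-1$. Embed $\GL_n(k)$ in a symmetric group $S_N$. Weak approximation and Krasner's lemma give a homomorphism $G_{\FF_q(T)}\to S_N$ with these restrictions up to conjugacy. Prescribing all cycle types at further places makes it surjective. The fixed field of the preimage of $\GL_n(k)$ then has places of the required kind. Finally, kill the wild ramification by an extension in which these three places split completely.

The condition at $w$ makes $\bar r$ absolutely irreducible. By the condition at $u$, it remains so on the geometric Galois group.

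\emph{Step 3: its deformation ring.} Let $S$ consist of $u,v,w$ and the ramified places, and let $z$ be a uniformizer at $u$. Let $R$ be the ring of deformations $r$ of $\bar r$ that are unramified outside $S$ and have $\det r(z)=1$. They are tame, and their determinants have finite order by class field theory.

The ring $R$ is finite over $\mco$. Otherwise there is a map $R\to k'[\![T]\!]$ with infinite image, for a finite field $k'$. By de Jong's conjecture \cite{dJ}, proved for odd $p$ by Gaitsgory \cite{Ga}, a representation of the fundamental group of a curve over $\FF_q$ with coefficients in $k'(\!(T)\!)$ has finite geometric image. A power of Frobenius centralizes that image, so it is a scalar, and its determinant has finite order. The whole image is therefore finite and all traces lie in $k'$. This is absurd, since traces generate $R$.

The local and global Euler characteristics of $\End(\bar r)$ vanish. Restriction to $v$ is onto on $\hh^2$, by Poitou--Tate duality, because $S\ne\{v\}$. So the framed global lifting ring has a presentation over $R^\square$ with equally many generators and relations. Removing the frame and imposing $\det r(z)=1$ takes $n^2$ more equations. Thus
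\[
R=A/(y_1,\dots,y_c),\qquad A=R^\square[\![X_1,\dots,X_g]\!],\qquad c=\dim A-1.
\]
By finiteness $(\boldsymbol y,\varpi)$ is $A$-regular, so $R$ is a flat complete intersection.

By Lafforgue \cite{La}, every $\bar E$-point $r$ of $R$ is pure of weight zero and comes from a cuspidal representation, compatibly with the local correspondence. The geometric $\hh^1$ of $\End(r)$ has weights at least one. Hence the only first order deformations of $r$ are twists by characters of the constant field, and $\det r(z)=1$ excludes these. So $R$ is reduced. It follows that $A$ is regular at the points of $R[1/p]$, that is, these points are generic at $v$.

\emph{Step 4: cusp forms.} Let
\[
Y=\GL_n(\cF)\backslash\GL_n(\mathbb A_\cF)/z^\ZZ\textstyle\prod_{s\notin S}\cK_s\prod_{s\in S}\cK_{1,s}.
\]
The types lifting that of $\bar r$ at $w$ correspond to cuspidal characters of $\bar G_w$. The sum $\epsilon$ of their idempotents lies in $\mco[\bar G_w]$ by \cite{BM}. So $\epsilon\,C_c(Y,\mco)$ consists of cusp forms, and has finite rank by Harder's theorem. Localize it at the maximal ideal of the unramified Hecke algebra defined by $\bar r$, and apply $e_s$ for all $s\in S\setminus\{v\}$. Call the result $\cS$, and write $H=H_v$ and $e=e_v$.

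The stabilizers of $\bar G_v$ on $Y$, and the automorphism groups of points of $Y$, are $\ell$-groups because $\cK_{1,w}$ is pro-$\ell$. So $\cS$ is projective over $\mco[\bar G_v]$, and its $\mco$-dual is the analogous space for $\bar r^\vee$ and $\psi^{-1}$. The ring $R$ acts on $\cS$ as the unramified Hecke algebra. It acts faithfully on $e\cS$, by Step~3 and the genericity of cuspidal representations. By Proposition~\ref{pr:centre}, each $e_sH_se_s$ acts on $e\cS$ through $R$.

Let $\sw$ be the Whittaker coefficient at a diagonal adele, chosen so that the local characters are unramified outside $S$ and are those defining $e_s$ at $s\in S$. It is $\mco$-valued, being an average over a pro-$\ell$ space. By Shintani's formula outside $S$, and \eqref{eq:whittaker} at $S$, every Whittaker coefficient of $f\in\cS$ has the form $\sw(thf)$, with $t$ an unramified Hecke operator and $h\in\bigotimes_{s\in S}H_s$. The Fourier expansion expresses each value of a cusp form as a finite sum of its Whittaker coefficients. Therefore
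\begin{equation}\label{eq:q-exp}
f\in\varpi\cS\quad\text{if }\sw(thf)\in\varpi\mco\text{ for all $t$ and $h$}.
\end{equation}
Since $\sw=\sw\circ e_s$ for all $s\in S$, this has three consequences.
\begin{enumerate}[\quad\rm(i)]
\item The functional $\sw$ generates $\Hom_\mco(e\cS,\mco)$ over $R$. As $R$ is Gorenstein and acts faithfully, $e\cS\cong R$.
\item If $eHf\subseteq\varpi\cS$, then $f\in\varpi\cS$.
\item One has $\cS=He\cS$, by (ii) for the dual space.
\end{enumerate}

\emph{Step 5: conclusion.} In \eqref{eq:factor} the map $\beta^*$ is now onto, and $\alpha^*$ is one-to-one modulo $\varpi$. So the cokernel of $C$ over $R$ is $\mco$-free. The same holds for the transpose, which is the $\mco$-dual map.

Let $N$ be either cokernel over $A$. By Steps~1 and~3 it is locally free at the points of $R[1/p]$, so the higher Koszul homology of $\boldsymbol y$ on $N$ is $\mco$-torsion. The Koszul Euler characteristic is thus
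\[
\chi(\boldsymbol y,\varpi;N)=\operatorname{rank}_\mco N/\boldsymbol yN=\operatorname{length}N/(\boldsymbol y,\varpi)N.
\]
By Serre's criterion \cite[Theorem~4.7.10]{BH}, this equality forces $(\boldsymbol y,\varpi)$ to be $N$-regular if $N\neq0$. So $N$ is MCM over $A$, and the theorem follows.
\end{proof}

\subsubsection*{Notes}
Function fields and de Jong's conjecture were used to study local deformation rings by Yao \cite{Yao}. For principal series types, the rings $R^\tau$ are closely related to schemes of commuting matrices. Sempliner and Yang \cite{SY} prove that the commuting scheme is normal and Cohen--Macaulay, through a comparison with the $q$-commuting scheme. We do not use their result.

\section{Congruence ideals of local deformation rings}\label{se:local}

In this section $\rho\colon G_K\to\GL_n(\mco)$ is any generic representation.

\subsection*{Fixed type}

\begin{theorem}\label{th:type}
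The ring $R^\tau$ is a modification of $R^\square$ with conductor $\fh(\rho)$. Hence
\[
\eta_\lambda(R^\tau)=\frac{\Tam(\rho)}{L(1,\Ad)\,\fh(\rho)}\,.
\]
\end{theorem}

\begin{proof}
We may assume $\rho$ is basic, of type $D$. Tame types index the Lusztig series of $\bar G$. For a set $\mathcal T$ of types, let $M$ be the image of $\Gamma$ in the part of $\Gamma\otimes E$ belonging to $\mathcal T$. As $\cP$ is projective, the quotient map generates $\Hom_G(\cP,\cP_M)$. Composition with it identifies $\Hom_G(\cP_M,\cP)$ with the ideal $\mathcal Z[\mathcal T]$ of functions vanishing outside $\mathcal T$. By Theorem~\ref{th:coker}, the ring $R^\square/\mathcal Z[\mathcal T]R^\square$ is MCM, and so is $\mco$-flat. It is therefore the reduced flat quotient whose points have type outside $\mathcal T$.

Taking for $\mathcal T$ the complement of $\{D\}$ shows that $R^\tau$ is MCM. Taking $\mathcal T=\{D\}$ shows that $Z_n[D]$ generates the ideal of all elements of $R^\square$ vanishing on the other types. As $R^\square$ is reduced, this ideal is the annihilator of $\Ker(R^\square\to R^\tau)$. Now apply Corollary~\ref{co:values} and Lemmas~\ref{le:conductor} and~\ref{le:tam}.
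\end{proof}

\begin{corollary}\label{co:cases}
The following statements hold.
\begin{enumerate}[\quad\rm(1)]
\item If $\rho$ is basic and involves a single orbit $\fo$, then $\fh(\rho)$ is generated by the values $Q_\mu(x;t_\fo)$.
\item If $\rho$ corresponds to an essentially square integrable representation, then $\eta_\lambda(R^\tau)=\Tam(\rho)$.
\item If $\rho\otimes E$ is a sum of characters with distinct restrictions to $I$, then
\[
\eta_\lambda(R^\tau)=\Tam(\rho)\cdot\fitt_\mco\big(\mco[\rho(G_K)]/\mco[\rho(I)]\big).
\]
\end{enumerate}
\end{corollary}

\begin{proof}
(1) Each $Y_\kappa$ has at most one element.

(2) There is one $\theta$, one orbit, and one segment $x=(y,ty,\dots,t^{m-1}y)$. Only $w=1$ contributes to $Q_\mu(x;t)$, which equals $x^\mu(t;t)_m$. Moreover $(t;t)_m=L(1,\Ad)^{-1}$.

(3) Both algebras decompose along \eqref{eq:tame}, so assume $\rho$ is basic, with characters $(\phi,\sigma)\mapsto(x_i,\zeta_i)$. Then $L(1,\Ad)^{-1}=(1-q^{-1})^n$, and $Q_\bD=(1-q^{-1})^n\prod x_i^{a(i)}$, where $\zeta_i$ is a root of $D_{a(i)}$. The ring $B_\kappa|_{Y_\kappa}$ is a direct summand, as a module, of the splitting algebra of $D$. The different of the latter is generated by the Vandermonde determinant $\Delta$. Pairing the $Q_\bD$ with the dual lattices, for all shapes, shows that $L(1,\Ad)\fh(\rho)$ is generated by the ratios
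\[
\det\big(x_i^{a_j}\zeta_i^{b_j}\big)_{i,j}\big/\Delta(\zeta_1,\dots,\zeta_n),\qquad a_j,b_j\in\ZZ.
\]
The numerators generate the index of $\mco[\rho(G_K)]$ in $\mco^n$, and the denominator generates that of $\mco[\rho(I)]$.
\end{proof}

\subsection*{Modified deformation rings}
Let $\nu$, $\Lt$ and $\pi'^{\,\nu}$ be as in the Introduction, for the representation of $\GL_n(K)$ attached to $\rho$. The ring below generalizes the modified unipotent deformation ring of \cite[Section~5]{IKM}.

\begin{theorem}\label{th:full}
There is a quotient $\Rt$ of $R^\square\otimes_\mco\Lt$ with the following properties.
\begin{enumerate}[\quad\rm(1)]
\item It is supported on the type $\tau$. Its fibre at a generic lift of that type, corresponding to $\pi'$, is the image of $\Lt\otimes\bar E$ in $\End(\pi'^{\,\nu})$.
\item It is a Gorenstein modification of $R^\square$, with conductor $(L(1,\Ad)^{-1})$.
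\end{enumerate}
In particular, $\eta_\lambda(\Rt)=\Tam(\rho)$.
\end{theorem}

\begin{proof}
The $\Lt$-module $\pi'^{\,\nu}$ is a tensor product over the inertial classes, and each factor depends only on $t_\fo$ and the segments. These data are preserved by \eqref{eq:tame}, up to scaling the variables by units. So we may assume that $\rho$ is basic and that $K$ is as in Section~\ref{se:ff}.

\emph{The lattice.} For an orbit $\fo$, let $M_\fo$ be the torsion-free quotient of the module $\Gamma$ for $\GL_{d_\fo}(\FF_q)$ that belongs to $\fo$. It is a lattice in a cuspidal representation. Write $\times$ for parabolic induction. The representation $M_\fo^{\times m}\otimes E$ has a constituent of multiplicity one attached to the index character of its endomorphism algebra. This constituent occurs in a generic representation of the corresponding type exactly when all its segments have length one \cite{SZ}. Let $M_{\fo,m}$ be its intersection with $M_\fo^{\times m}$, and let $M$ be induced from all the $M_{\fo,\nu_{\fo,j}}$.

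In depth zero, compact induction commutes with parabolic induction over $\mco$ \cite{Dat}; that is, $\cP_{M'\times M''}\cong\cP_{M'}\times\cP_{M''}$. The centre acts on $\cP_{M_{\fo,m}}$ through $\Lambda=\mco[x_1^{\pm1},\dots,x_m^{\pm1}]^{S_m}$, and it maps onto $\Lambda$ because $\det(1+z\phi)=\prod(1+z^{d_\fo}x_i)$. Hence $\Lt$ acts on $\cP_M$, extending the action of $\mathcal Z$.

By second adjunction, $\Hom_\cK(M,\pi')$ is the multiplicity space of $\bigotimes M_{\fo,\nu_{\fo,j}}$ in a Jacquet module of $\pi'$. We choose between the parabolic and its opposite to match our ordering of segments. Then \cite{BK} identifies this $\Lt$-module with $\pi'^{\,\nu}$. If the segments of $\pi'$ are in general position, the geometric lemma shows that it is the sum of the characters given by the admissible distributions, each occurring once.

\emph{The module $\Hom_G(\cP,\cP_M)$ is free of rank one over $\Lt$.} By Proposition~\ref{pr:centre}, $\Hom_G(\cP,-)$ is the top derivative. It is exact and takes parabolic induction to tensor product \cite[\S3]{He}. So it suffices to treat $M_{\fo,m}$. For $M_\fo$ we get a torsion-free quotient of the centre, namely $\mco[x^{\pm1}]$. For $M_\fo^{\times m}$ we therefore get $\mco[x_1^{\pm1},\dots,x_m^{\pm1}]$. For $M_{\fo,m}$ we get a $\Lambda$-submodule with $\mco$-flat quotient, which becomes a direct summand of rank one on inverting $p$. As $\Lambda[1/p]$ is factorial, that summand is generated by a primitive Laurent polynomial. By Gauss's lemma this polynomial generates the submodule over $\Lambda$.

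\emph{The ring.} Let $\alpha$ be a generator, and put $\xi_j(f)=\beta_jf\alpha$ for $f\in\Lt$. Define $\Rt$ to be the image of
\[
(\xi_j)\colon R^\square\otimes_{Z_n}\Lt\longrightarrow(R^\square)^b.
\]
The kernel is an ideal, since $\Hom_G(\cP_M,\cP)$ is a $\Lt$-module. By Theorem~\ref{th:coker} the cokernel is MCM. Hence $\Rt$ is MCM and, as $R^\square$ is Gorenstein, the $\xi_j$ generate $\Hom_{R^\square}(\Rt,R^\square)$.

At a generic $\pi'$ the value of $\xi_j(f)$ is the scalar $\alpha^*f\beta_j^*$. In \eqref{eq:factor} the first map is onto and the second is one-to-one. So these scalars all vanish exactly when $f$ kills $\pi'^{\,\nu}$. Since the cokernel is locally free there, (1) follows. In particular $\Rt$ has rank one at $\lambda$, and is a modification.

For segments in general position, $f\mapsto\xi_j(f)(\pi')$ is a combination of admissible characters. Taking one segment of length two, and the rest of length one, verifies the hypothesis of Lemma~\ref{le:trace}(2). Thus $\xi_j=\Tr_\nu(u_j\,\cdot)$ with $u_j\in\Lt$. On the other hand, $\Tr_\nu$ also involves only admissible characters at points in general position, and such points are dense in $\operatorname{Spec}R^\tau$. So by (1) and Lemma~\ref{le:trace}(1), it defines a map $\Rt\to R^\square$.

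Therefore $\Tr_\nu$ generates $\Hom_{R^\square}(\Rt,R^\square)$ over $\Rt$, and $\Rt$ is Gorenstein. Its conductor is generated by $\lambda(\Tr_\nu(1))$, which is $L(1,\Ad)^{-1}$ by Lemma~\ref{le:trace}(3). The last claim follows from Lemmas~\ref{le:conductor} and~\ref{le:tam}.
\end{proof}

\subsection*{Rank two}
Let $n=2$, and assume $\rho$ is not a twist of an unramified representation. As in \cite{IKM}, let $m_q$ and $n_q$ be the largest integers $j$ such that $\rho|_I$ and $\rho$, respectively, are scalar modulo $\varpi^j$. Put $a_q=m_q-n_q$ for a principal series, and $a_q=0$ otherwise. Put $b_q=\min\{m_q,\ord_\varpi(q+1)\}$ for a special representation, and $b_q=0$ otherwise.

\begin{proposition}\label{pr:two}
One has $\eta_\lambda(R^\tau)=\varpi^{a_q}\Tam(\rho)$ and $\delta_\lambda(R^\tau)=n_q+b_q$.
\end{proposition}

\begin{proof}
The first formula is Corollary~\ref{co:cases}. If $\rho|_{I'}$ is not scalar, all $\rho_\theta$ have rank one, $R^\tau$ is regular, and $m_q=n_q=0$. Otherwise twist so that $\rho$ is basic.

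For a principal series, $R^\tau$ classifies commuting pairs with the characteristic polynomial of $\sigma$ fixed. Commutation says that the $2\times3$ matrix formed by the trace zero parts of $\phi$ and $\sigma$ has rank at most one. Up to free variables, $R^\tau$ is thus a hypersurface section of this determinantal ring. Its defect is $n_q$, by (c) and \cite[Proposition~4.2]{IKM}.

For a supercuspidal, $p$ divides $q+1$. The ring $R^\tau$ is cut out by $\tr\phi=\tr\phi\sigma=0$ and the two equations fixing the characteristic polynomial of $\sigma$. It is a complete intersection, and $n_q=0$.

For a special representation the formula is \cite[Theorem~5.13]{IKM}, except when $p\mid q+1$ and $m_q>0$. In that case, diagonalizing $\phi$ shows that $R^\tau$ is a power series ring over
\[
\mco[\![s,X,Y]\!]/\big(XY,\ sX,\ (q^2-1+qs)Y\big),
\]
with $\lambda(s)=\lambda(Y)=0$ and $\ord_\varpi\lambda(X)=m_q$. So $\Phi_\lambda(R^\tau)$ has length $m_q+b_q$. Here $n_q=0$, and $\Tam(\rho)=(\varpi^{m_q})$ by \cite[Corollary~6.11]{IKM}.
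\end{proof}

Presentations of all these rings of rank two were found by Shotton \cite{Sh16}.

\section{Number theoretic applications}\label{se:NT}

\subsection*{The factorization formula}
Return to the setting of Theorem~\ref{th:main}. Let $R$ be the ring of conjugate self-dual deformations of $\bar r_\pi$, in the sense of \cite{CHT}, that are Fontaine--Laffaille above $p$, unrestricted at $\Sigma$, and unramified elsewhere. We use the following known facts.
\begin{enumerate}[\quad\rm(G1)]
\item The ring $R$ is finite over $\mco$. Indeed each choice of local components at $\Sigma$ contains an automorphic point, and so gives a finite quotient \cite[Theorems~4.4.1, 2.3.2]{BLGGT}.
\item Every $\bar E$-point of $R$ is automorphic \cite[Theorem~4.2.1]{BLGGT}, and hence generic at $\Sigma$. Its adjoint Selmer group over $\bar E$ vanishes \cite[Theorem~A]{Al}. Thus $R[1/p]$ is reduced.
\item One has $R=A/(y_1,\dots,y_c)$, where $A$ is a power series ring over $\widehat\bigotimes_{v\in\Sigma}R_v^\square$ and $c=\dim A-1$; see \cite[\S\S2.2--2.3]{CHT}.
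\end{enumerate}

\begin{proposition}\label{pr:global}
For $v\in\Sigma$ let $R'_v$ be a modification of $R^\square_v$, and let $R'$ be the base change of $\widehat\bigotimes R'_v$ to $R$. Then $R'$ is finite and flat over $\mco$, and
\[
\eta_\lambda(R')=\fitt_\mco\hh^1_{\mathrm f}(F^+,\Ad\otimes E/\mco)\prod_{v\in\Sigma}\eta_\lambda(R'_v).
\]
If each $R'_v$ is a quotient of $R_v^\square$, then $\delta_\lambda(R')=\sum_v\delta_\lambda(R'_v)$.
\end{proposition}

\begin{proof}
By (G1) and (G3), the sequence $(\boldsymbol y,\varpi)$ is regular on every nonzero MCM $A$-module. So $R'$ is flat, and $R$ is a flat complete intersection.

By (G2) the $y_i$ are independent in the cotangent module of $A$, so $\Phi_\lambda(A)\to\Phi_\lambda(R)$ is one-to-one. The dual of $\Phi_\lambda(R)$ is the Selmer group of $\Ad\otimes E/\mco$ with no condition at $\Sigma$ and the Bloch--Kato condition elsewhere; above $p$ this uses the smoothness of the Fontaine--Laffaille rings. For $v\in\Sigma$, genericity makes $\hh^1_{\mathrm f}$ the divisible part of the local $\hh^1$, so the dual of $\Phi_\lambda(R_v^\square)$ is $\hh^1/\hh^1_{\mathrm f}$. The dual map is restriction. As in \cite[Section~6]{IKM}, we obtain an exact sequence
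\[
0\to\hh^1_{\mathrm f}(F^+,\Ad\otimes E/\mco)\to\Phi_\lambda(R)^\vee\to\prod_{v\in\Sigma}\Phi_\lambda(R_v^\square)^\vee\to0.
\]
With (a), this proves the formula for $R'=R$. To get it in general, divide both sides by $\prod\fc(R'_v)$ and use Lemma~\ref{le:conductor}. The same lemma shows that the defect is additive in the completed tensor product, and by (c) it is unchanged modulo $\boldsymbol y$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Take $R'_v=R_v^\tau$. Then $R'$ is flat and reduced, it is generated by traces of Frobenius elements, and its points are the $\pi'$ defining $\TT$. So $R'=\TT$.

Next take $R'_v=\Rt_v$. Both $R'$ and $\fullT$ are $\mco$-flat quotients of $R\otimes\bigotimes\Lt_v$. By Theorem~\ref{th:full}(1) they have the same fibres over the reduced ring $R[1/p]$, so they are equal.

Now combine Proposition~\ref{pr:global} with Theorems~\ref{th:type} and~\ref{th:full}, and with Corollary~\ref{co:cases}(2).
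\end{proof}

\subsection*{Newforms of arbitrary level}
Let $p$ be odd, and $f$ a newform of level $N$ prime to $p$, of any character, and of weight between $2$ and $p-1$. Assume that $\bar\rho_f$ is absolutely irreducible on $G_{\QQ(\zeta_p)}$. Divide the primes of $N$ into sets $\Sigma$ and $\mathfrak D$, with $f$ special at the primes in $\mathfrak D$. Consider the newforms congruent to $f$, of the same weight and character, that are unramified outside $N$, lie in the same Bernstein components at $\Sigma$, and have the same local components at $\mathfrak D$. Let $\TT^{\mathfrak D}$ and $\fullT^{\mathfrak D}$ be their anemic and full Hecke algebras, with $U$-operators at $\Sigma$ in the second case.

\begin{theorem}\label{th:newforms}
Put $\mathfrak s=\fitt_\mco\hh^1_{\mathrm f}(\QQ,\Ad^0\rho_f\otimes E/\mco)\prod_{q\in\mathfrak D}(\varpi^{n_q})$. Then
\[
\eta_\lambda(\fullT^{\mathfrak D})=\mathfrak s\prod_{q\in\Sigma}\Tam_q,\qquad
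\eta_\lambda(\TT^{\mathfrak D})=\mathfrak s\prod_{q\in\Sigma}\frac{\Tam_q}{L_q(1,\Ad)\,\fh(\rho_q)}\,.
\]
If $f$ is not a twist of an unramified representation at any $q\in\Sigma$, then
\[
\eta_\lambda(\TT^{\mathfrak D})=\mathfrak s\prod_{q\in\Sigma}\varpi^{a_q}\Tam_q,\qquad
\delta_\lambda(\TT^{\mathfrak D})=\sum_{q\in\Sigma}(n_q+b_q)+\sum_{q\in\mathfrak D}2n_q.
\]
\end{theorem}

\begin{proof}
Use deformations of fixed determinant that are unrestricted at $N$. Properties (G1) and (G2) follow from the $R=\TT$ theorem of \cite{DFG}, and (G3) is the usual presentation. So Proposition~\ref{pr:global} holds with $\Ad^0$ in place of $\Ad$.

The determinant on inertia is constant on $R_q^\tau$ and $\Rt_q$. As $p$ is odd, the lifting ring with that condition is a power series ring in one variable over the ring with fixed determinant. By (b) and (c), fixing the determinant changes neither the congruence ideals nor the defects. For $q\in\mathfrak D$, take a twist of the Steinberg ring. It is Cohen--Macaulay, with congruence ideal $(\varpi^{n_q})$ and defect $2n_q$ \cite[Theorem~5.13]{IKM}. Now argue as for Theorem~\ref{th:main}, and use Proposition~\ref{pr:two}.
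\end{proof}

For weight two, trivial character and squarefree $N$, this recovers the congruence ideals of \cite[Theorem~6.3]{IKM}. The term $b_q$ is absent there because fixing $U_q$ modulo $\varpi$ discards one of the two Steinberg components when $p\mid q+1$.

\subsection*{Other levels}
Any level subgroup at $q$ singles out a union of components of the lifting ring. The formula in Proposition~\ref{pr:global} need not hold for such a union.

\begin{example}\label{ex:cartan}
Let $p\ge7$ and $\mco=\ZZ_p$. Let $f$ correspond to an elliptic curve with good reduction at $p$ and with $\bar\rho_f$ surjective. Let $R$ be the deformation ring in the proof above, made unrestricted also at some prime congruent to $1$ modulo $p$. It is a complete intersection, and $\Phi_\lambda(R)\ne0$ by Proposition~\ref{pr:global}. So it maps onto $\FF_p[\varepsilon]/(\varepsilon^2)$.

As $\hh^1(\GL_2(\FF_p),\Ad^0)=0$, the image of the resulting representation contains the perfect group $\mathrm{SL}_2(\FF_p[\varepsilon]/(\varepsilon^2))$. By Chebotarev's theorem there are infinitely many primes $q$ such that $p$ exactly divides $q+1$ and $T_q$ maps to $\varepsilon$. Fix one, and add the level structure at $q$ given by a non-split Cartan subgroup of $\GL_2(\FF_q)$. The forms congruent to $f$ at this level are those that are unramified or supercuspidal at $q$. Let $\TT'\subseteq R\times\TT^{\mathrm{sc}}$ be their anemic Hecke algebra, and $R'_q$ the corresponding union of local components.

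Both kinds of component occur, so $R'_q$ is not regular, and $\eta_\lambda(R'_q)\ne\ZZ_p$ by \cite[Theorem~2.6]{IKM}. The factorization formula would give $\eta_\lambda(\TT')=\eta_\lambda(R)\,\eta_\lambda(R'_q)$.

However, $\TT'$ contains $\tr\phi=(T_q,0)$ and $\sum_{j=0}^{p-1}\tr\sigma^j=(2p,0)$. So it contains $(p,T_q)R\times0$. The image of $R[\Ker\lambda]$ in the Gorenstein artinian ring $R/pR$ lies in the socle, and hence in the nonzero ideal $(T_q)$. Thus $R[\Ker\lambda]\times0\subseteq\TT'$, and $\eta_\lambda(\TT')=\eta_\lambda(R)$.
\end{example}

\end{document}
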